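\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{quest}{Question}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matC}{\mathbb{C}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matCP}{\mathbb{CP}}
\newcommand{\hol}{\mathrm{hol}}

\title{Conformally flat homology 4-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kuiper proved that the sphere is the only closed simply connected manifold with a conformally flat metric. We show that in dimension four this rigidity is not detected by homology. More precisely:
\begin{enumerate}
\item There are infinitely many conformally flat integral homology 4-spheres;
\item An even unimodular form is the intersection form of a closed conformally flat 4-manifold with $H_1=0$ if and only if its signature vanishes.
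\end{enumerate}
All the examples are aspherical. They are built by deforming a right-angled hyperbolic polytope inside the conformal 4-sphere until its cusps match those of some hyperbolic knot complements, multiplied by a circle.
\end{abstract}

\maketitle

\section*{Introduction}

We study here the homology of closed conformally flat 4-manifolds. A Riemannian manifold is \emph{conformally flat} if every point has a neighbourhood that is conformal to an open set of $\matR^n$. Manifolds are smooth, and homology has integer coefficients unless we specify others.

\subsection*{Kuiper's theorem}
A closed simply connected conformally flat $n$-manifold is conformal to the round sphere \cite{Ku}. It is natural to ask what remains of this statement if we only require that $H_1$ vanishes. Is there a conformally flat homology sphere other than $S^n$? Can a conformally flat manifold have the homology of a simply connected manifold, like $S^2\times S^2$, that is excluded by Kuiper's theorem?

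In dimension three the answer is well known: most $1/n$ surgeries on a hyperbolic knot are hyperbolic homology spheres \cite{Th}, and hyperbolic metrics are conformally flat. In dimension four no hyperbolic homology sphere is known, and to the best of our knowledge both questions were open.

\subsection*{Dimension four}
We answer both of them affirmatively. We write $\#_k(S^2\times S^2)$ for the connected sum of $k$ copies of $S^2\times S^2$, which is $S^4$ when $k=0$.

\begin{teo} \label{main:teo}
For every $k\geq 0$ there are infinitely many closed orientable 4-manifolds $X$, with pairwise non-isomorphic fundamental groups, such that:
\begin{enumerate}
\item $X$ has a conformally flat metric;
\item There is a map $X\to \#_k(S^2\times S^2)$ that induces isomorphisms on all integral homology groups;
\item $X$ is aspherical.
\end{enumerate}
In particular there are infinitely many conformally flat integral homology 4-spheres.
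\end{teo}

Let us compare each of the three properties with earlier work.

\subsubsection*{{\rm (1)} Conformally flat metrics}
Closed conformally flat 4-manifolds are abundant. Kapovich \cite{K} showed that every closed spin 4-manifold becomes conformally flat after a connected sum with some other closed 4-manifold, whose homology is not prescribed. Akbulut and Kalafat \cite{AK} obtained infinite families with $b_1\to\infty$ and $\chi\to-\infty$ by compactifying some products of a hyperbolic 3-manifold and a circle, following Braam \cite{Br}. The difficulty in Theorem \ref{main:teo} is to keep the homology small.

Gursky \cite{G} proved that a closed orientable conformally flat 4-manifold with $\chi>0$ and positive scalar curvature is conformal to $S^4$. Theorem \ref{main:teo} shows that the curvature hypothesis cannot be dropped, even for homology spheres.

\subsubsection*{{\rm (2)} Homology}
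The signature of a closed oriented conformally flat 4-manifold is zero, because it is proportional to the integral of $|W^+|^2-|W^-|^2$. An even unimodular form with signature zero is the intersection form of some $\#_k(S^2\times S^2)$. Therefore Theorem \ref{main:teo} has the following consequence.

\begin{cor}
An even unimodular form is the intersection form of a closed conformally flat 4-manifold with $H_1=0$ if and only if its signature is zero.
\end{cor}

\subsubsection*{{\rm (3)} Asphericity}
The first aspherical integral homology 4-spheres were found by Ratcliffe and Tschantz \cite{RT2}. They are Dehn fillings of a cusped hyperbolic 4-manifold $M_1$, which Ivan\v si\'c \cite{I, I2} identified with the complement of five tori in $S^4$. Infinitely many of these fillings carry Einstein metrics, by a theorem of Anderson \cite{A}. Our homology spheres also contain $M_1$, but its cusps are closed in a different way.

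\subsection*{The construction}
In a Dehn filling one attaches a solid torus times a circle to each cusp. We attach instead $N\times S^1$, where $N$ is the exterior of a hyperbolic knot in a homology 3-sphere, as in the knot surgery of Fintushel and Stern \cite{FS}. The effect on homology is the same. Both $M_1$ and $N\times S^1$ are conformally flat, but the two complete structures cannot be glued, so we must deform both. Deforming geometric pieces until they match along tori is a known strategy in dimension three, see \cite{K3}.

The manifold $M_1$ is tessellated into copies of a right-angled polytope $P\subset \matH^4$. We use the description of $M_1$ by a colouring of $P$, and of its filling $S^4$ in terms of pairs of facets with the same colour, given by Martelli \cite{M}, see also \cite{IMM}. We see $\matH^4$ as a hemisphere of $S^4$ and move the ten spheres that bound $P$, keeping all the right angles. This opens the five cusps. Deformations of hyperbolic manifolds as conformally flat manifolds were studied by Johnson and Millson \cite{JM}, and deformations of right-angled 4-polytopes inside $\matH^4$ by Kerckhoff and Storm \cite{KS} and by Martelli and Riolo \cite{MR}.

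On $N$ we use hyperbolic cone metrics. If $N$ is amphichiral, the matching reduces to one real equation for each of the five ideal vertices of $P$. It turns out that $P$ moves with five parameters, and we solve the five equations with Brouwer's fixed point theorem.

\subsection*{Further questions}
Our construction produces only spin 4-manifolds, and we do not settle the following cases.

\begin{quest}
Is there a conformally flat 4-manifold with the integral cohomology ring of $\matCP^2\#\overline{\matCP}{}^2$?
\end{quest}

Connected sums of conformally flat manifolds are conformally flat, so one example would realise all the odd forms with signature zero.

\begin{quest}
For which $n\geq 5$ is there a conformally flat integral homology $n$-sphere with infinite fundamental group?
\end{quest}

\subsection*{Structure of the paper}
Section \ref{cusped:section} introduces the polytope $P$ and some cusped manifolds $M_d$ tessellated by it. We deform $P$ in Section \ref{deform:section} and construct the knots in Section \ref{knots:section}. The pieces are assembled in Section \ref{glue:section}, where Theorem \ref{main:teo} is proved.

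\section{The cusped manifolds} \label{cusped:section}
We define for every $d\geq 1$ a cusped hyperbolic 4-manifold $M_d$, and show that it has a Dehn filling homotopy equivalent to $\#_{d-1}(S^2\times S^2)$. The case $d=1$ is taken from \cite{M}, and hyperbolic link complements in connected sums of copies of $S^2\times S^2$ already appear in \cite{S}.

\subsection{The polytope} \label{P:subsection}
There is a finite-volume right-angled polytope $P\subset \matH^4$ with ten facets, five ideal vertices, and orbifold Euler characteristic $1/16$, see \cite{PV, RT}. As in \cite[Section 3.1]{M}, we can name its facets $a_j,b_j$ and its ideal vertices $v_j$, with $j\in \matZ/5\matZ$, so that the link of $v_j$ is a cube whose pairs of opposite faces lie in
\begin{equation} \label{pairs:eqn}
\{a_j,b_j\}, \qquad \{b_{j-1},b_{j+1}\}, \qquad \{a_{j-2},a_{j+2}\}.
\end{equation}
The two facets in each of these 15 pairs are tangent at infinity. Any other two distinct facets meet orthogonally.

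We denote by $P^\circ$ the compact manifold with corners obtained from $P$ by removing five small open horoballs centred at the ideal vertices. It has five additional facets, that we call the \emph{cubes}.

\subsection{The manifolds}
Let $W$ be the group generated by the reflections in the facets of $P$. We use the same letter for a facet and its reflection. Fix $d\geq 1$ and set
$$d_0=d, \qquad d_1=d_2=d_3=d_4=1.$$
Let $K_d$ be the normal subgroup of $W$ generated by the five elements $(a_jb_j)^{d_j}$. When $j\neq 0$ the element $a_j=b_j$ is central in the quotient, because $a_j$ commutes with $b_i$ and $b_j$ commutes with $a_i$ for all $i\neq j$. Therefore
$$G_d = W/K_d = D_d\times (\matZ/2\matZ)^4,$$
where $D_d$ is the dihedral group of order $2d$ generated by $a_0$ and $b_0$.

A non-trivial torsion element of $W$ is conjugate to a product of reflections in pairwise adjacent facets. These facets have distinct indices, so the product is non-trivial in $G_d$ and $K_d$ is torsion-free. The group $K_d$ also preserves the orientation. Hence $M_d=\matH^4/K_d$ is an orientable hyperbolic manifold, made of $32d$ copies of $P$, with $\chi(M_d)=2d$.

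Its compact core $M_d^\circ$ is obtained from $G_d\times P^\circ$ by identifying $(g,\xi)$ with $(ge,\xi)$ whenever $\xi$ lies in the facet $e\in\{a_j,b_j\}$. The three pairs \eqref{pairs:eqn} generate in $G_d$ a direct product of three dihedral groups of orders $2d_j,4,4$. So every boundary component of $M_d^\circ$ lying above $v_j$ is a product of three circles, subdivided into $2d_j$, $4$, and $4$ segments. We call the first circle the \emph{meridian}.

\subsection{Dehn filling}
Let $Y_d$ be the closed manifold obtained by attaching a copy of $D^2\times S^1\times S^1$ to every boundary component of $M_d^\circ$, respecting the product structures, so that the meridians bound discs.

\begin{prop} \label{Y:prop}
The manifold $Y_d$ is homotopy equivalent to $\#_{d-1}(S^2\times S^2)$.
\end{prop}
\begin{proof}
Every conjugate of $(a_jb_j)^{d_j}$ in $W$ is represented by a meridian, up to conjugation in $K_d=\pi_1(M_d)$. These elements generate $K_d$, so $Y_d$ is simply connected. Since $\chi(Y_d)=2d$ we get $b_2(Y_d)=2(d-1)$. In particular $Y_1$ is a homotopy sphere. The action of $G_d$ extends to $Y_d$ and $a_1$ reverses the orientation, so the signature of $Y_d$ is zero.

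The kernel of $G_d\to G_1$ is the cyclic group of order $d$ generated by $a_0b_0$. It rotates the meridian of the unique boundary component above $v_0$ and permutes freely the other components. Hence $Y_d\to Y_1$ is the cyclic $d$-fold covering branched along the core torus $T\subset Y_1$ of the filling at $v_0$.

By Alexander duality $H_1(Y_1\setminus T)=\matZ$ is generated by the meridian. It follows that $T=f^{-1}(0)$ for some smooth $f\colon Y_1\to \matC$ having $0$ as a regular value, and that
$$Y_d\cong \big\{(y,w)\in Y_1\times \matC \ \big|\ w^d=f(y)\big\}.$$
This is a regular level set in the spin manifold $Y_1\times \matC$, so it is spin. The intersection form of $Y_d$ is thus even, with rank $2(d-1)$ and signature zero. We conclude because closed simply connected 4-manifolds with isomorphic forms are homotopy equivalent \cite{Mi}.
\end{proof}

\section{Deforming the polytope} \label{deform:section}
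We construct here a five-parameter family of conformally flat structures on $M_d^\circ$, with an explicit form near the boundary. The outcome is Proposition \ref{M:prop}.

\subsection{Conformal coordinates} \label{coord:subsection}
We write $\matR^{5,1}=\matC\times\matC\times\matR\times\matR$, with quadratic form $|z|^2+|w|^2+h^2-u^2$. The conformal sphere $S^4$ is the set of rays in the future light cone. A unit spacelike vector $e$ determines the ball $\langle \xi,e\rangle\leq 0$ in $S^4$, its boundary sphere, and the reflection in this sphere.

Consider an orthogonal decomposition $\matR^{5,1}=U\oplus V\oplus V'$ into three planes, with $U$ Lorentzian. We identify $U$ with $\matR^{1,1}$ and both $V,V'$ with $\matC$. A point of $S^4$ whose components $\xi_V,\xi_{V'}$ are non-zero is represented by a unique vector
$$\xi = \big(\cosh r\,(\sinh t,\cosh t),\ \sinh r\, e^{i\varphi},\ e^{i\psi}\big), \qquad \sinh r=\frac{|\xi_V|}{|\xi_{V'}|}>0.$$
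In these coordinates the conformal structure of $S^4$ is represented by
\begin{equation} \label{metric:eqn}
\big(dr^2+\cosh^2 r\, dt^2+\sinh^2 r\, d\varphi^2\big)+d\psi^2.
\end{equation}
The term in brackets is the metric of $\matH^3$ in cylindrical coordinates around a geodesic. In particular, the product of a hyperbolic 3-manifold and a circle of any length is conformally flat.

\subsection{Configurations}
A \emph{configuration} consists of ten unit spacelike vectors $a_j,b_j\in\matR^{5,1}$ that are pairwise orthogonal, except for the pairs \eqref{pairs:eqn}, where we write
$$\langle a_j,b_j\rangle=-c_j, \qquad \langle b_{j-1},b_{j+1}\rangle=-y_j, \qquad \langle a_{j-2},a_{j+2}\rangle=-x_j.$$
The outward normals of $P$ form a configuration in $\matR^{4,1}$ with $c_j=y_j=x_j=1$. We are interested in the configurations with
\begin{equation} \label{open:eqn}
c_j=\cosh l_j, \quad y_j=\cos\theta_j, \quad x_j=\cos\omega_j, \qquad l_j>0, \quad 0<\theta_j,\omega_j<\pi/2.
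\end{equation}
In that case the three pairs \eqref{pairs:eqn} span, in this order, three orthogonal planes $U_j,V_j,V'_j$ as in Section \ref{coord:subsection}. We denote by $r_j$ the corresponding radial coordinate. For a suitable choice of the other coordinates, the intersection of the six balls is
\begin{equation} \label{box:eqn}
0\leq t\leq l_j, \qquad 0\leq\varphi\leq\theta_j, \qquad 0\leq \psi\leq\omega_j
\end{equation}
in the coordinate domain, provided that it is not empty there. The six reflections preserve $r_j$ and act as the reflections in the faces of this box.

We say that a configuration satisfying \eqref{open:eqn} \emph{carries $P$ with radius $R>0$} if $P^\circ$ embeds in the intersection of its ten balls in such a way that:
\begin{itemize}
\item each facet $a_j$, $b_j$ is contained in the corresponding sphere;
\item the cube at $v_j$ is the box \eqref{box:eqn} in the level set $r_j=R$, and $r_j\leq R$ on a neighbourhood of this cube in $P^\circ$.
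\end{itemize}

\begin{lemma} \label{collar:lemma}
A configuration that carries $P$ with radius $R$ induces a conformally flat structure on $M_d^\circ$. Every boundary component above $v_j$ has a collar conformal to
$$(R-\varepsilon,R]\times \matR/2d_jl_j\matZ\times\matR/4\theta_j\matZ\times\matR/4\omega_j\matZ$$
with coordinates $(r,t,\varphi,\psi)$ and metric \eqref{metric:eqn}. The $t$-circle is the meridian.
\end{lemma}
\begin{proof}
A point of $P^\circ$ that lies in $n$ of the facets $a_j,b_j$ belongs to $2^n$ copies of $P^\circ$ in $M_d^\circ$. The corresponding $n$ spheres are pairwise orthogonal, so by reflecting the embedded $P^\circ$ in them we get a chart near that point. The transition maps are M\"obius transformations. A collar of a boundary component is made of $2d_j\times 4\times 4$ copies of the region \eqref{box:eqn} with $R-\varepsilon<r\leq R$, glued by reflections.
\end{proof}

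\subsection{A symmetric family}
Let $\zeta=e^{2\pi i/5}$ and let $\gamma$ be the golden ratio, so that
$$2\cos(2\pi/5)=\gamma^{-1}, \qquad 2\cos(4\pi/5)=-\gamma, \qquad \gamma-\gamma^{-1}=1, \qquad \gamma^2+\gamma^{-2}=3.$$
For $0<x\leq 1$ we set
$$p=1-\gamma^{-1}x, \qquad q=1+\gamma x, \qquad c=\sqrt{pq}=\sqrt{1+x-x^2},$$
$$A=\sqrt{\frac{2p}5}, \qquad B=\sqrt{\frac{2q}5}, \qquad s=\sqrt{\frac{c+1-2x}{10}}, \qquad s'=\sqrt{\frac{c-1+2x}{10}},$$
and we consider the vectors
\begin{equation} \label{vectors:eqn}
a_j=\big(A\zeta^j,\ B\zeta^{2j},\ s,\ s'\big), \qquad b_j=\big({-B}\zeta^j,\ -A\zeta^{2j},\ -s,\ s'\big).
\end{equation}
Writing $\delta=2\pi(i-j)/5$, we find
\begin{align*}
5\langle a_i,a_j\rangle & = 2p\cos\delta+2q\cos 2\delta+1-2x, \\
5\langle b_i,b_j\rangle & = 2q\cos\delta+2p\cos 2\delta+1-2x, \\
5\langle a_i,b_j\rangle & = -c\,(2\cos\delta+2\cos 2\delta+1).
\end{align*}
For $i-j=0,\pm 1,\pm 2$ the first line equals $5,-5x,0$, the second equals $5,0,-5x$, and the third equals $-5c,0,0$. Therefore \eqref{vectors:eqn} is a configuration with $c_j=c$ and $x_j=y_j=x$. We denote it by $\mathcal C_x$. When $x<1$ it satisfies \eqref{open:eqn} and spans $\matR^{5,1}$.

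\begin{prop} \label{carry:prop}
For every $x<1$ close enough to $1$ there is an $R\in(0,1)$ such that all the configurations sufficiently close to $\mathcal C_x$ carry $P$ with radius $R$.
\end{prop}
\begin{proof}
We use the following standard consequence of transversality. Suppose that a compact set $Q$ in a manifold is defined by finitely many smooth inequalities $f_i\leq 0$, and that at every point of $Q$ the functions $f_i$ that vanish have independent differentials. Fix a compact neighbourhood of $Q$. After a $C^1$-small perturbation of the functions, the inequalities define in this neighbourhood a manifold with corners that lies close to $Q$, and is diffeomorphic to $Q$ by a map that respects the facets.

At $x=1$ we have $s=0$. The vectors \eqref{vectors:eqn} then span $\matR^{4,1}=\{h=0\}$, have the Gram matrix of $P$, and have negative product with $(0,0,0,1)$. So they are the outward normals of a copy of $P$. We identify $\matH^4$ conformally with the hemisphere $h>0$ of $S^4$, whose points are represented by the null vectors $\xi$ with $h=1$.

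We have $s^2=(1-x)/4+O((1-x)^2)$, so near $x=1$ we can use $s$ as a parameter, and $x,A,B,s'$ are smooth functions of $s^2$. Consider the sums
\begin{align*}
n_j = b_{j-1}+b_{j+1} & = \big({-\gamma^{-1}}B\zeta^j,\ \gamma A\zeta^{2j},\ -2s,\ 2s'\big), \\
n'_j = a_{j-2}+a_{j+2} & = \big({-\gamma}A\zeta^j,\ \gamma^{-1}B\zeta^{2j},\ 2s,\ 2s'\big).
\end{align*}
At $s=0$ we have $p=\gamma^{-2}$ and $q=\gamma^2$, so $B=\gamma^2A$ and the two sums are equal to the same null vector $\nu_j$. This vector represents $v_j$. The function $\beta_j=-\langle\xi,\nu_j\rangle$ is positive on the hemisphere, and the sets $1/\beta_j>H$ are the horoballs centred at $v_j$. Thus for a fixed large $H$ the truncated polytope $P^\circ$ is defined in the hemisphere by
\begin{equation} \label{ineq:eqn}
\langle \xi,a_j\rangle\leq 0, \qquad \langle\xi,b_j\rangle\leq 0, \qquad 1/\beta_j\leq H.
\end{equation}

Let now $s>0$. The vectors $n_j$ and $b_{j-1}-b_{j+1}$ form an orthogonal basis of $V_j$, with squared norms $2-2x$ and $2+2x$. Hence
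$$(2-2x)|\xi_{V_j}|^2=\langle\xi,n_j\rangle^2+\frac{1-x}{1+x}\langle\xi,b_{j-1}-b_{j+1}\rangle^2=(\beta_j+2s)^2+O(s^2).$$
In the same way $(2-2x)|\xi_{V'_j}|^2=(\beta_j-2s)^2+O(s^2)$. Both expressions are smooth in $(\xi,s)$, also at $s=0$, where they are positive. Taking their ratio we get
$$\sinh r_j=1+\frac{4s}{\beta_j}+O(s^2).$$
Therefore $(\sinh r_j-1)/4s$ converges to $1/\beta_j$ as $s\to 0$, with all derivatives, on the compact subsets of the hemisphere. So for small $s$ the inequalities
\begin{equation} \label{ineq2:eqn}
\langle \xi,a_j\rangle\leq 0, \qquad \langle\xi,b_j\rangle\leq 0, \qquad \frac{\sinh r_j-1}{4s}\leq H
\end{equation}
are a small perturbation of \eqref{ineq:eqn}, and define a copy of $P^\circ$ in a fixed compact neighbourhood of the original one. The last inequality reads $r_j\leq R$ with $\sinh R=1+4sH$. For small $s$ we have $R<1$, since $\sinh 1>1$.

Fix such an $s$. The functions $r_j$ depend smoothly on the configuration near $\mathcal C_x$, so \eqref{ineq2:eqn} still defines a copy of $P^\circ$ for all the nearby configurations. Its cube at $v_j$ is a non-empty compact subset of the box \eqref{box:eqn} in $r_j=R$. It is also open in the box, because all the other inequalities are strict along the cube. Hence it is the whole box.
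\end{proof}

\subsection{Five parameters}
We now break the symmetry, and show that the five ratios $l_j/\theta_j$ can be varied independently.

\begin{prop} \label{five:prop}
Let $x<1$ be close enough to $1$. There is a smooth family of configurations through $\mathcal C_x$, parametrised by the points $\rho=(\rho_0,\ldots,\rho_4)$ of an open subset of $\matR^5$, such that $l_j/\theta_j=\rho_j$ for all $j$.
\end{prop}
\begin{proof}
The 15 numbers $c_j,x_j,y_j$ determine a symmetric $10\times 10$ matrix $\mathcal G$, the candidate Gram matrix. At $\mathcal C_x$ it has rank 6. Its kernel $Z$ is the 4-dimensional space of linear relations among the vectors \eqref{vectors:eqn}.

Choose six of these vectors that form a basis, and let $S(\mathcal G)$ be the Schur complement of the corresponding $6\times 6$ block. It is a symmetric $4\times 4$ matrix. For nearby $\mathcal G$, we can realise the block by a nearby basis depending smoothly on $\mathcal G$, and the other four vectors are determined by their products with the basis. The ten vectors have Gram matrix $\mathcal G$ precisely when $S(\mathcal G)=0$. By the inverse function theorem it is then enough to show that the map
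$$(c_j,x_j,y_j)_j\longmapsto \big(S(\mathcal G),\ l_0/\theta_0,\ldots,l_4/\theta_4\big)\in\matR^{10}\times\matR^5$$
has injective differential at $\mathcal C_x$.

A variation $\dot{\mathcal G}$ lies in the kernel of $dS$ if and only if it vanishes on $Z\times Z$ as a bilinear form. So the kernel of our differential is invariant under the cyclic shift of the indices. If it is non-trivial, its complexification contains a non-zero vector
$$(\dot c_j,\dot x_j,\dot y_j)=(\dot c,\dot x,\dot y)\,\zeta^{-mj},$$
and after a complex conjugation we may suppose that $m\in\{0,2,4\}$. We write $c=\cosh l$ and $x=\cos\theta$. The condition that $l_j/\theta_j$ is stationary reads
\begin{equation} \label{ratio:eqn}
\dot y=-\frac{\theta\sin\theta}{l\sinh l}\,\dot c.
\end{equation}
From $\sinh^2l=\cos\theta\,(1-\cos\theta)$ we obtain the power series expansion
\begin{equation} \label{expansion:eqn}
\frac{l^2}{\theta^2}=\frac 12-\frac 38\theta^2+O(\theta^4).
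\end{equation}
In particular \eqref{ratio:eqn} tends to the equation $\dot y=-2\dot c$ as $x\to 1$.

By \eqref{vectors:eqn}, the complexification of $Z$ is spanned by the four relations
$$\sum_j\zeta^{nj}(\alpha_n a_j+\alpha'_n b_j)=0, \qquad
(\alpha_n,\alpha'_n)=\begin{cases} (\sqrt q,\sqrt p) & n=1,4, \\ (\sqrt p,\sqrt q) & n=2,3.\end{cases}$$
We evaluate $\dot{\mathcal G}$ on two relations $n,n'$ with $n+n'\equiv m$ modulo 5, and get
$$(\alpha_n\alpha'_{n'}+\alpha_{n'}\alpha'_n)\,\dot c+2\alpha_n\alpha_{n'}\cos\frac{4\pi(n-n')}5\,\dot x+2\alpha'_n\alpha'_{n'}\cos\frac{2\pi(n-n')}5\,\dot y=0.$$
The pairs $(n,n')$ are $(1,1),(3,4)$ for $m=2$, then $(2,2),(1,3)$ for $m=4$, and $(1,4),(2,3)$ for $m=0$. They give:
$$
\begin{array}{lll}
m=2: & c\,\dot c+q\,\dot x+p\,\dot y=0, & (p+q)\,\dot c-\gamma c\,\dot x+\gamma^{-1}c\,\dot y=0, \\[2pt]
m=4: & c\,\dot c+p\,\dot x+q\,\dot y=0, & (p+q)\,\dot c+\gamma^{-1}c\,\dot x-\gamma c\,\dot y=0, \\[2pt]
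m=0: & 2c\,\dot c+\gamma^{-1}q\,\dot x-\gamma p\,\dot y=0, \quad & 2c\,\dot c-\gamma p\,\dot x+\gamma^{-1}q\,\dot y=0.
\end{array}
$$

For $m=2$ and $m=4$ we pass to the limit $x\to 1$, where $c=1$, $p=\gamma^{-2}$, $q=\gamma^2$ and $\dot y=-2\dot c$. The two systems in $(\dot c,\dot x)$ have matrices
$$\begin{pmatrix} 1-2\gamma^{-2} & \gamma^2 \\ 3-2\gamma^{-1} & -\gamma\end{pmatrix}, \qquad
\begin{pmatrix} 1-2\gamma^{2} & \gamma^{-2} \\ 3+2\gamma & \gamma^{-1}\end{pmatrix}.$$
Each has three positive entries and a negative one, so it is invertible. By continuity, for $x$ close to $1$ the two equations and \eqref{ratio:eqn} have no non-zero common solution.

For $m=0$ we subtract the two equations and find $\dot x=\dot y$. Since $\gamma^{-1}q-\gamma p=2x-1$, we then have $2c\,\dot c=(1-2x)\,\dot x$. This says that the variation is tangent to the symmetric family $\mathcal C_x$. By \eqref{expansion:eqn} the ratio $l/\theta$ has non-zero derivative along this family when $\theta>0$ is small, so the variation is zero also in this case.
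\end{proof}

We fix one value of $x$ to which both Propositions \ref{carry:prop} and \ref{five:prop} apply. Together with Lemma \ref{collar:lemma}, they yield the following.

\begin{prop} \label{M:prop}
There are a number $R\in(0,1)$, a compact interval $I\subset(0,\infty)$ with non-empty interior, and continuous functions $\theta_j,\omega_j\colon I^5\to(0,\infty)$ with this property. For every $\rho\in I^5$ the manifold $M_d^\circ$ has a conformally flat structure with collars as in Lemma \ref{collar:lemma}, where $\theta_j=\theta_j(\rho)$, $\omega_j=\omega_j(\rho)$, and $l_j=\rho_j\theta_j(\rho)$.
\end{prop}

\section{The knots} \label{knots:section}
We construct here the 3-manifolds that will close the cusps. A \emph{knot exterior} is the exterior of a knot in some integral homology 3-sphere. Its \emph{longitude} is the slope on the boundary that is null-homologous in the exterior.

\begin{prop} \label{N:prop}
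Let $R\in(0,1)$ and let $I',J\subset(0,\infty)$ be compact intervals with non-empty interior. There are a knot exterior $N$ and a continuous map $\sigma\colon J\to I'$ such that:
\begin{enumerate}
\item The interior of $N$ has a complete hyperbolic metric of finite volume;
\item For every $\alpha\in J$ the compact manifold $N$ has a hyperbolic metric in which a collar of $\partial N$ is isometric to
$$[R,1)\times\matR/\alpha\sigma(\alpha)\matZ\times\matR/\alpha\matZ, \qquad dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\varphi^2,$$
and the $t$-circle is the longitude.
\end{enumerate}
We can choose $N$ so that the volume in {\rm (1)} is arbitrarily large.
\end{prop}

The collar has no twist, and this will follow from an orientation-reversing symmetry. Its shape will be adjusted by taking finite coverings, as is done for cusp shapes by Nimershiem \cite{N}.

\subsection{Hyperbolic Dehn filling} \label{Thurston:subsection}
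We recall Thurston's theorem in the form that we need, see \cite[Chapters 4 and 5]{Th}, \cite{NZ}, and \cite[Appendix B]{BP}. Let $E$ be a compact oriented 3-manifold whose interior has a complete hyperbolic metric of finite volume. Assign to every boundary torus $T$ a coefficient $\kappa_T\in H_1(T,\matR)\cup\{\infty\}$. If $\kappa=(\kappa_T)$ is close enough to $(\infty,\ldots,\infty)$, it determines a hyperbolic metric on the interior of $E$, with holonomy $\hol_\kappa\colon\pi_1(E)\to{\rm PSL}_2(\matC)$ and with linear complex length maps $L_T\colon H_1(T,\matR)\to\matC$. These depend continuously on $\kappa$, and the following hold.
\begin{enumerate}
\item[(a)] If $\kappa_T=\infty$ then $L_T=0$ and the end at $T$ is a cusp. Otherwise $L_T$ is an isomorphism with $L_T(\kappa_T)=2\pi i$, and the end is the punctured tube
$$(0,R_T)\times\matC/L_T(H_1(T,\matZ))$$
with coordinates $(r,t+i\varphi)$ and metric $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\varphi^2$.
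\item[(b)] As $\kappa\to(\infty,\ldots,\infty)$, the radii $R_T$ tend to infinity, the volume tends to that of the complete metric, and $L_T$ tends up to a complex factor to the Euclidean structure of the cusp at $T$.
\item[(c)] Every representation close to the complete holonomy is conjugate to some $\hol_\kappa$. Two coefficients give conjugate representations if and only if they differ by the signs of some $\kappa_T$, and then the maps $L_T$ agree up to sign.
\end{enumerate}
If $\kappa_T$ is a primitive integral class, the completion of the end is the smooth Dehn filling along $\kappa_T$.

\subsection{An amphichiral link}
Consider the Hopf link in $S^3\subset\matC^2$, with components $H_0=\{z=0\}$ and $H_\infty=\{w=0\}$. Its exterior is $T^2\times[0,1]$. We denote by $\mu$ and $\lambda$ the circles of $T^2$ along which $\arg z$ and $\arg w$ vary. So $\mu$ is the meridian of $H_0$, while $\lambda$ is both the longitude of $H_0$ and the meridian of $H_\infty$. The involution
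$$\tau(z,w)=(-z,\bar w)$$
reverses the orientation and acts freely on $T^2\times [0,1]$, with $\tau_*\mu=\mu$ and $\tau_*\lambda=-\lambda$. The quotient $Q$ is the product of a Klein bottle and an interval.

We use a theorem of Myers \cite[Theorem 1.1]{My}: in a compact connected 3-manifold, orientable or not, with no spheres or projective planes in the boundary, every knot is concordant to an \emph{excellent} one. This means that its exterior is $\mathbb{RP}^2$-irreducible, boundary-irreducible and Haken, and that all its incompressible surfaces with $\chi=0$ are boundary-parallel. Let $C_Q\subset Q$ be an excellent knot that is concordant to a trivial knot contained in a ball. By Thurston's hyperbolisation theorem \cite{Th2}, the interior of its exterior has a complete hyperbolic metric of finite volume. We frame $C_Q$ by transporting the zero framing of the trivial knot along the concordance.

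The knot $C_Q$ is null-homotopic, so it lifts to two framed knots $C$ and $\tau(C)$ in $T^2\times [0,1]$. Let $E$ be the exterior of the link
$$H_0\cup H_\infty\cup C\cup\tau(C)\subset S^3.$$
It is hyperbolic, and $\tau$ acts on it as an orientation-reversing isometry. Given positive integers $m,n,e$ and a real number $\alpha\geq 0$, we assign the following coefficients:
\begin{itemize}
\item the class $(2\pi m/\alpha)\,\mu$ at $H_0$, which means $\infty$ when $\alpha=0$;
\item the class $n\lambda$ at $H_\infty$;
\item the slope $1/e$ at $C$, with respect to its framing, and its image under $\tau$ at $\tau(C)$.
\end{itemize}
If $m,n,e$ are large, Section \ref{Thurston:subsection} applies to these coefficients $\kappa$ for all $\alpha\in J\cup\{0\}$. We denote by $L$ the complex length map at $H_0$.

\begin{lemma} \label{real:lemma}
For large $m,n,e$ and for all $\alpha\in J$ we have $L(\mu)=i\alpha/m$ and $L(\lambda)\in\matR\setminus\{0\}$.
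\end{lemma}
\begin{proof}
The first equality follows from (a). Since $\tau$ is an orientation-reversing isometry of the complete metric, the complex conjugate of $\hol_\kappa\circ\tau_*$ is close to the complete holonomy, up to conjugation. By (c) it is conjugate to some $\hol_{\kappa'}$, whose complex length maps are
$$L'_T=\pm\overline{L_{\tau(T)}\circ\tau_*}.$$
Hence $\kappa'_T=\pm\tau_*(\kappa_{\tau(T)})$, and this equals $\pm\kappa_T$ by our choice of coefficients. Again by (c) we get $L'_T=\pm L_T$. At $H_0$ this says that
$$\big(L(\mu),L(\lambda)\big)=\pm\big(\overline{L(\mu)},-\overline{L(\lambda)}\big).$$
The sign is negative because $L(\mu)$ is imaginary and non-zero. So $L(\lambda)$ is real, and it is non-zero since $L$ is an isomorphism.
\end{proof}

\subsection{Coverings}
We can now prove Proposition \ref{N:prop}. Take the covering of degree $mn$ of $T^2\times[0,1]$ determined by the subgroup generated by $m\mu$ and $n\lambda$. It is again the exterior of a Hopf link $\tilde H_0\cup\tilde H_\infty\subset S^3$, with meridians $m\mu$ and $n\lambda$.

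The preimage of $C\cup\tau(C)$ is a framed link $\tilde C$ with $2mn$ components. By lifting the concordance we see that $\tilde C$ is concordant, as a framed link in the exterior of the Hopf link, to a union of zero-framed trivial knots lying in disjoint balls. So every component of $\tilde C$ has framing zero, and has linking number zero with all the other components and with $\tilde H_0$.

The slopes chosen at $C$ and $\tau(C)$ lift to slopes $\pm 1/e$ on the components of $\tilde C$. Let $N$ be obtained from the exterior of $\tilde H_0$ by surgery on $\tilde C$ along these slopes. In the exterior of $\tilde H_0\cup\tilde C$ the meridians form a basis of the first homology and all the longitudes are null-homologous. The surgery therefore kills exactly the meridians of $\tilde C$. We deduce that $N$ is a knot exterior, with longitude $n\lambda$.

We now lift the metric determined by $\kappa$ to the covering of $E$. At $\tilde H_\infty$ and at $\tilde C$ the coefficients become primitive integral classes. By completing these ends we get a smooth hyperbolic metric on the interior of $N$.

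For $\alpha=0$ this metric is complete, and by (b) its volume is asymptotic to $mn\cdot{\rm Vol}(E)$ as $m,n,e\to\infty$. This proves (1) and the last assertion.

For $\alpha\in J$ the end of $N$ is a punctured tube. By (b) its radius is larger than $1$ if $m,n,e$ are large. By Lemma \ref{real:lemma} its lattice is generated by $L(m\mu)=i\alpha$ and by the real number $L(n\lambda)$. Removing the region $r<R$, we obtain a metric as in (2) with
$$\sigma(\alpha)=\frac{n|L(\lambda)|}{\alpha}=\frac nm\left|\frac{L(\lambda)}{L(\mu)}\right|.$$
This is a continuous function of $\alpha$. By (b), the ratio $|L(\lambda)/L(\mu)|$ converges uniformly on $J$ as $m,n,e\to\infty$ to a constant $\sigma_0>0$ that depends only on $E$. We fix the rational number $n/m$ so that $\sigma_0n/m$ lies in the interior of $I'$, and then take $m,n,e$ large. We get $\sigma(J)\subset I'$, and Proposition \ref{N:prop} is proved.

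\section{The closed manifolds} \label{glue:section}
We prove here Theorem \ref{main:teo}. We fix $k\geq 0$ and set $d=k+1$.

\subsection{The conformally flat metric}
Let $R$, $I$, $\theta_j$, $\omega_j$ be given by Proposition \ref{M:prop}. Choose a compact interval $J\subset(0,\infty)$ whose interior contains $4\theta_j(\rho)$ for all $j$ and all $\rho\in I^5$. For each $j$ we apply Proposition \ref{N:prop} with $I'=(d_j/2)I$, and get a knot exterior $N_j$ with a map $\sigma_j\colon J\to(d_j/2)I$. The continuous map
$$I^5\longrightarrow I^5, \qquad \rho\longmapsto\left(\frac 2{d_j}\,\sigma_j\big(4\theta_j(\rho)\big)\right)_{j=0,\ldots,4}$$
has a fixed point $\rho$ by Brouwer's theorem. We give $M_d^\circ$ the conformally flat structure determined by $\rho$, and we give $N_j$ the hyperbolic metric determined by $\alpha_j=4\theta_j(\rho)$. The fixed point equation says that
$$\alpha_j\sigma_j(\alpha_j)=4\theta_j\cdot\frac{d_j\rho_j}2=2d_jl_j.$$

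The Riemannian product $N_j\times\matR/4\omega_j\matZ$ is conformally flat, and its boundary has the collar
$$[R,1)\times\matR/2d_jl_j\matZ\times\matR/4\theta_j\matZ\times\matR/4\omega_j\matZ$$
with metric \eqref{metric:eqn}. This is the continuation beyond $r=R$ of the collar of Lemma \ref{collar:lemma}. We attach one copy of $N_j\times\matR/4\omega_j\matZ$ to every boundary component of $M_d^\circ$ above $v_j$, by identifying the points with the same coordinates.

The result is a closed orientable 4-manifold $X$. The conformal structures of the pieces fit smoothly, since they are represented by \eqref{metric:eqn} on both sides of each gluing torus. Every metric in the resulting conformal class is conformally flat. This proves Theorem \ref{main:teo}-(1).

\subsection{Homology}
We identify $\partial N_j$ with $\partial D^2\times S^1$ using the coordinates $(t,\varphi)$. The $t$-circle is null-homologous in $N_j$, so the $\varphi$-circle generates $H_1(N_j)=\matZ$. Since $D^2\times S^1$ is a $K(\matZ,1)$, the identification extends to a map $N_j\to D^2\times S^1$ that induces isomorphisms in homology.

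We multiply these maps by the identity of the circle, and extend them by the identity of $M_d^\circ$. The $t$-circles are the meridians of $M_d^\circ$, so we get a map $X\to Y_d$. It induces isomorphisms in homology, by the Mayer--Vietoris sequence and the five lemma. Theorem \ref{main:teo}-(2) now follows from Proposition \ref{Y:prop}.

\subsection{The fundamental group}
The pieces $M_d^\circ$ and $N_j\times S^1$ are aspherical and their boundary 3-tori are $\pi_1$-injective, because $M_d$ and the interior of $N_j$ have complete hyperbolic metrics of finite volume. Hence $X$ is aspherical, and Theorem \ref{main:teo}-(3) is proved. It remains to distinguish infinitely many examples.

\begin{lemma} \label{centraliser:lemma}
The non-solvable centralisers of non-trivial elements of $\pi_1(X)$ are precisely the conjugates of the subgroups $\pi_1(N_j)\times\matZ$ carried by the attached pieces.
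\end{lemma}
\begin{proof}
The group $\pi_1(X)$ acts on the Bass--Serre tree of the decomposition into pieces. Every edge joins a vertex of type $M$ to a vertex of type $N$. Let $g\neq 1$. If $g$ has an axis, its centraliser acts on the axis by translations, with kernel contained in an edge group $\matZ^3$. So the centraliser is solvable.

Suppose that $g$ fixes a vertex. Distinct maximal parabolic subgroups of $\pi_1(M_d)$ intersect trivially, so $g$ fixes at most one edge at each vertex of type $M$. Its fixed subtree is therefore either a single vertex of type $M$, or it contains exactly one vertex of type $N$. In both cases the centraliser of $g$ fixes that vertex, and is hence the centraliser of $g$ in $\pi_1(M_d)$ or in $\pi_1(N_j)\times\matZ$. This is abelian, unless $g$ lies in the factor $\matZ$, in which case it is the whole of $\pi_1(N_j)\times\matZ$.
\end{proof}

The quotient of $\pi_1(N_j)\times\matZ$ by its centre is $\pi_1(N_j)$. So by Lemma \ref{centraliser:lemma} and Mostow--Prasad rigidity the group $\pi_1(X)$ determines the largest of the volumes of the complete metrics on $N_0,\ldots,N_4$. By Proposition \ref{N:prop} we can make this number as large as we like. We thus get infinitely many pairwise non-isomorphic fundamental groups, and this completes the proof of Theorem \ref{main:teo}.

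\end{document}
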